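\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\coh}{coh}
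\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\Cone}{Cone}

\title[Triangles without morphisms]{Triangles without morphisms determine the enhancement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Discard all morphisms of a triangulated category and keep only the list of triples of objects that occur in distinguished triangles. We prove that for perfect complexes, and for the bounded derived category of coherent sheaves, on a normal projective variety of dimension at least two this list determines the ground field, the category, and its DG enhancement. More precisely, every bijection onto the objects of a Hom-finite enhanced triangulated category that preserves the list is induced by a quasi-equivalence. It follows that such a bijection between derived categories of projective varieties is given by a kernel on the product, and that over a finite field the derived Hall algebra with its basis determines the derived category.
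\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A triangulated category usually arises as the homotopy category of a pretriangulated DG category, which is then called its enhancement \cite{BK}. In general the passage to the homotopy category loses information. There are triangulated categories over a field with inequivalent enhancements \cite{RV,RSV}, and there are exact equivalences that do not lift to enhancements \cite{HXZ}.

In algebraic geometry the situation is better. Orlov \cite{Or} proved that an exact equivalence between derived categories of smooth projective varieties is a Fourier--Mukai functor. Lunts and Orlov \cite{LO} proved that the categories $\Perf(X)$ and $D^b(\coh X)$ have unique enhancements when $X$ is quasi-projective. When $X$ is projective and $\cO_X$ has no zero-dimensional torsion, they showed that every exact equivalence with an enhanced category lifts to a quasi-equivalence. These theorems were generalized in \cite{CS,An,CNS1,CNS2}. All such results begin with a functor, so the morphisms, their linear structure and their composition are given in advance.

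In this paper we show that the morphisms are not needed. For objects $A$ and $C$ of a triangulated category $\cT$ denote by $A*C$ the set of isomorphism classes of objects $B$ for which there exists a distinguished triangle
$$
A\lto B\lto C\lto A[1].
$$
The ternary relation $B\in A*C$ is exactly what one needs to write down the relations $[B]=[A]+[C]$ of the Grothendieck group. It records neither the arrows of a triangle nor the number of triangles with given vertices. We call a bijection $\varphi$ between the isomorphism classes of objects of $\cT$ and of $\cT'$ a {\it collineation} if it preserves this relation in both directions.

A collineation need not come from a functor. There are collineations between categories over fields of different characteristics, and there are collineations that do not preserve direct sums (Example \ref{dvr}). Our main result says that none of this happens for projective varieties of dimension at least two.

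\begin{theorem}\label{imain}{\rm (=Theorem \ref{main}).}
Let $X$ be a normal projective variety of dimension at least $2$, put $k=H^0(X,\cO_X)$, and let $\cT$ be $\Perf(X)$ or $D^b(\coh X)$ with its standard enhancement $\cT_{dg}$. Let $\cC$ be a pretriangulated DG category over any field $k'$ such that $H^0(\cC)$ has finite-dimensional Hom spaces. Then for every collineation $\varphi$ from $\cT$ to $H^0(\cC)$ there are an embedding of fields $k'\hookrightarrow k$ of finite degree and a $k'$-linear quasi-equivalence
$$
\Phi:\cT_{dg}\lto\cC
$$
such that $H^0(\Phi)(E)\cong\varphi(E)$ for all $E\in\cT$. The embedding and the isomorphism class of the functor $H^0(\Phi)$ are determined by $\varphi$.
\end{theorem}

An exact equivalence induces a collineation. So for these varieties Theorem \ref{imain} contains the strong uniqueness theorem \cite[Th.~9.9]{LO}. It also gives Orlov's representability theorem for equivalences and the Bondal--Orlov reconstruction theorem \cite{BO} with a collineation in place of a functor (Corollaries \ref{kernel} and \ref{BO}). Over a finite field it shows that To\"en's derived Hall algebra \cite{To}, with its basis, determines the derived category. In fact it is enough to know which structure constants vanish (Corollary \ref{hall}).

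The central step is a general result that involves neither geometry nor enhancements. It recovers morphisms between the members of what we call a coordinate sequence (Definition \ref{coord}). The powers of a sufficiently ample line bundle on $X$ form such a sequence.

\begin{theorem}\label{igen}{\rm (=Theorem \ref{gen}).}
Let $\varphi$ be a collineation between Hom-finite triangulated categories $\cT$ and $\cT'$, and let $\{P_i\}_{i\in\bbZ}$ be a coordinate sequence in $\cT$. Then the assignment $P_i\mapsto\varphi(P_i)$ extends to an additive isomorphism $\theta$ of the corresponding full subcategories such that $\varphi(\Cone(s))\cong\Cone(\theta(s))$ for every nonzero $s:P_i\to P_j$ with $i<j$.
\end{theorem}

Section \ref{coll} contains the first properties of collineations, and Section \ref{results} the statements of the results. In Section \ref{prel} we show that the operation $*$ sees the points and lines of the projective spaces $\bbP\Hom(P_i,P_j)$, and that it sees composition up to a scalar. The arguments have to avoid direct sums, which are not yet known to be preserved. In Section \ref{pfgen} the fundamental theorem of projective geometry turns this into a proof of Theorem \ref{igen}. In Section \ref{cons} we construct a fully faithful quasi-functor from $\cC$ to complexes of sheaves on $X$, and in Section \ref{pfmain} we show that it is inverse to $\varphi$ on every object. The applications are in Section \ref{appl}.

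Two ideas are borrowed. The use of the fundamental theorem of projective geometry on linear systems in order to recover a field and a variety goes back to Bogomolov and Tschinkel \cite{BT}. It is also the basis of the reconstruction theorems of Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS}. The lifting of an ordinary subcategory to an enhancement by truncating complexes of morphisms is taken from \cite[\S4]{LO}. The closest earlier result known to us that uses exact sequences without their arrows is Saito's recovery of the Zariski topology from the Grothendieck monoid of $\coh X$ \cite{Sa}. In our setting the variety itself cannot be recovered in general, because it may have Fourier--Mukai partners.

Theorem \ref{imain} does not cover curves, non-normal schemes or non-projective varieties. Some restriction is necessary, since the statement is false for a point. We do not know whether it holds for curves of genus at least two.

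\section{Triangulated categories and collineations}\label{coll}

We use the language of DG categories and quasi-functors as in \cite[\S1]{LO}. A quasi-functor between pretriangulated DG categories induces an exact functor between their homotopy categories. We call it a quasi-equivalence if this functor is an equivalence. A triangulated category is {\it Hom-finite} if it is linear over a field and all its Hom spaces are finite-dimensional.

We do not distinguish in notation between an object and its isomorphism class. For a morphism $f:A\to B$ we denote by $j_f:B\to\Cone(f)$ the second arrow of a distinguished triangle on $f$. Rotation of triangles gives
$$
B*A[1]=\{\Cone(f)\mid f\in\Hom(A,B)\}.
$$
The octahedral axiom gives $\Cone(fs)\in\Cone(s)*\Cone(f)$ for composable $s$ and $f$.

\begin{defi}
A {\it collineation} from $\cT$ to $\cT'$ is a bijection $\varphi$ between their sets of isomorphism classes of objects such that $\varphi(A*C)=\varphi(A)*\varphi(C)$ for all $A,C\in\cT$.
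\end{defi}

An object is called a {\it brick} if its endomorphism ring is a division ring.

\begin{lemma}\label{basic}
Let $\varphi$ be a collineation between Hom-finite triangulated categories. Then
\begin{enumerate}
\item[a)] $\varphi(0)=0$ and $\varphi(A[1])=\varphi(A)[1]$;
\item[b)] $\Hom(A,B)=0$ if and only if $\Hom(\varphi A,\varphi B)=0$;
\item[c)] $A$ is a brick if and only if $\varphi A$ is a brick;
\item[d)] $\varphi$ takes the smallest strictly full triangulated subcategory containing a given set of objects to the smallest one containing the image of this set.
\end{enumerate}
\end{lemma}

\begin{proof}
The zero object is the only $Z$ with $Z*A=\{A\}$ for all $A$, and $A[1]$ is the only $C$ with $0\in A*C$. This proves a). Part d) follows, because a strictly full triangulated subcategory is a nonempty set of classes closed under shifts and under $*$.

Next we note that $\Cone(f)\cong B\oplus A[1]$ forces $f=0$. Indeed, in the exact sequence
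$$
\Hom(A,A)\stackrel{f}{\lto}\Hom(A,B)\lto\Hom(A,\Cone(f))\lto\Hom(A,A[1])
$$
the dimension of the third term is then the sum of the dimensions of its neighbours, so the first arrow vanishes. Hence $\Hom(A,B)=0$ if and only if $B*A[1]$ has one element. Similarly, for $A\ne0$ the classes $0$ and $A\oplus A[1]$ are cones only of automorphisms and of the zero endomorphism, respectively. So $A$ is a brick if and only if $A*A[1]$ has exactly two elements.
\end{proof}

\begin{example}\label{dvr}
In the bounded derived category of a hereditary abelian category every object is the sum of its shifted cohomology objects. Moreover, $B\in A*C$ if and only if there is a long exact sequence
$$
\cdots\lto H^i(A)\lto H^i(B)\lto H^i(C)\lto H^{i+1}(A)\lto\cdots.
$$
So a bijection between the objects of two hereditary categories that preserves the triples occurring in short exact sequences gives a collineation. In particular, the categories of perfect complexes over any two fields are related by a collineation.

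Now consider modules of finite length over a discrete valuation ring $(R,\mathfrak m)$. They are classified by partitions. By the theorem of Green and Klein (see \cite{Fu}), a module of type $\lambda$ is an extension of modules of types $\mu$ and $\nu$ if and only if the Littlewood--Richardson coefficient $c^\lambda_{\mu\nu}$ is nonzero. This condition does not depend on $R$ and is invariant under transposition of partitions. Thus transposition defines a collineation, and it exchanges $R/\mathfrak m\oplus R/\mathfrak m$ with $R/\mathfrak m^2$.
\end{example}

\section{Coordinate sequences and statement of the main results}\label{results}

\begin{defi}
We write $A\prec B$ if $A$ and $B$ are bricks and
$$
\Hom(B,A)=\Hom(B,A[1])=\Hom(A,B[-1])=0.
$$
\end{defi}

By Lemma \ref{basic} collineations of Hom-finite categories preserve this relation.

\begin{defi}\label{coord}
Let $\cT$ be Hom-finite over $k$. A sequence of objects $\{P_i\}_{i\in\bbZ}$ with $\End(P_i)=k$ is a {\it coordinate sequence} if the following conditions hold for all $i<j$:
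\begin{enumerate}
\item[a)] $P_i\prec P_j$ and $\dim\Hom(P_i,P_j)\ge3$;
\item[b)] for $l>j$ the composition of nonzero morphisms $P_i\to P_j\to P_l$ is nonzero;
\item[c)] for every nonzero $s:P_i\to P_j$ there is an object $Z$ with $P_i\prec Z$ and $P_j\prec Z$ such that
$$
\{t\in\Hom(P_i,P_j)\mid \Hom(P_j,Z)\circ t=0\}=ks.
$$
\end{enumerate}
\end{defi}

\begin{theo}\label{gen}
Let $\cT$ and $\cT'$ be Hom-finite triangulated categories over fields $k$ and $k'$, let $\varphi$ be a collineation from $\cT$ to $\cT'$, and let $\{P_i\}$ be a coordinate sequence in $\cT$. Denote by $\cP$ and $\cP'$ the full subcategories with objects $P_i$ and $P'_i=\varphi(P_i)$. Then there is an additive isomorphism of categories $\theta:\cP\to\cP'$ such that $\theta(P_i)=P'_i$ and
$$
\varphi(\Cone(s))\cong\Cone(\theta(s))
$$
for every nonzero $s:P_i\to P_j$ with $i<j$. There is an embedding $k'\hookrightarrow k$ of finite degree for which $\theta$ is $k'$-linear.
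\end{theo}

By a projective variety we mean an integral scheme $X$ that is projective over some field. We regard it as a scheme over the field $H^0(X,\cO_X)$. The categories $\Perf(X)$ and $D^b(\coh X)$ are Hom-finite full subcategories of $D(\Qcoh X)$. Their {\it standard enhancements} are the corresponding full DG subcategories of $\cD_{dg}(\Qcoh X)$, the DG quotient of complexes of quasi-coherent sheaves by acyclic ones.

\begin{theo}\label{main}
Let $X$ be a normal projective variety of dimension at least $2$ and put $k=H^0(X,\cO_X)$. Let $\cT$ be $\Perf(X)$ or $D^b(\coh X)$, with standard enhancement $\cT_{dg}$. Let $\cC$ be a pretriangulated DG category over a field $k'$ such that $H^0(\cC)$ is Hom-finite over $k'$, and let $\varphi$ be a collineation from $\cT$ to $H^0(\cC)$. Then
\begin{enumerate}
\item there are an embedding $k'\hookrightarrow k$ of finite degree and a $k'$-linear quasi-equivalence $\Phi:\cT_{dg}\to\cC$ such that $H^0(\Phi)(E)\cong\varphi(E)$ for all $E\in\cT$;
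\item if an exact equivalence $F:\cT\to H^0(\cC)$ induces $\varphi$ and is $k'$-linear for some embedding $k'\hookrightarrow k$, then this is the embedding of {\rm(1)} and $F\cong H^0(\Phi)$.
\end{enumerate}
\end{theo}

\begin{remark}\label{degree}
In this situation the $k'$-dimension of every Hom space in $H^0(\cC)$ is divisible by $[k:k']$. So the embedding is an isomorphism as soon as some object of $H^0(\cC)$ has endomorphism ring $k'$.
\end{remark}

\section{Preliminary lemmas}\label{prel}

The lemmas of this section hold in any triangulated category. We will apply them both in $\cT$ and in $\cT'$, so we allow the endomorphism rings of bricks to be arbitrary division rings.

\begin{lemma}\label{cones}
Let $g:N\to B$ and $g':N'\to B$ be morphisms with isomorphic cones. Assume that $\Hom(B,N[m])=\Hom(B,N'[m])=0$ for $m=0,1$. Then $g'=bga$ for some isomorphisms $a:N'\to N$ and $b:B\to B$.
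\end{lemma}

\begin{proof}
By assumption, composition with $j_g$ is a bijection $\End(B)\to\Hom(B,\Cone(g))$, and likewise for $g'$. Let $h:\Cone(g)\to\Cone(g')$ be an isomorphism. Write $hj_g=j_{g'}b$ and $h^{-1}j_{g'}=j_gb'$. Then $b$ and $b'$ are mutually inverse. Complete $(b,h)$ to a morphism of triangles. Its third component $N\to N'$ is an isomorphism, and we let $a$ be its inverse.
\end{proof}

For $A\prec B$ put
$$
\Pi(A,B)=\{\Cone(f)\mid 0\ne f\in\Hom(A,B)\}.
$$
We call the set of all $bfa$, where $a$ and $b$ are automorphisms of $A$ and $B$, the {\it orbit} of $f$.

\begin{lemma}[Points]\label{points}
Let $A\prec B$. The map $f\mapsto\Cone(f)$ identifies the set of nonzero orbits with $\Pi(A,B)$, and
$$
\Pi(A,B)=\{Q\in B*A[1]\mid\Hom(Q,B)=0\}.
$$
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{cones}. Since $\Hom(A[1],B)=0$, the group $\Hom(\Cone(f),B)$ is the kernel of the map $\End(B)\to\Hom(A,B)$, $b\mapsto bf$. As $B$ is a brick, this kernel vanishes exactly when $f\ne0$.
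\end{proof}

For any object $C$ put
$$
\Sigma(C)=\{Q\in\Pi(A,B)\mid C\in Q*A[1]\}.
$$
We regard $\Hom(A,B)$ as a right vector space over $\End(A)$. For a subspace $W$ denote by $[W]\subset\Pi(A,B)$ the set of cones of the nonzero elements of $W$.

\begin{lemma}[Lines]\label{lines}
Let $A\prec B$. Every nonempty set $\Sigma(C)$ equals $[W]$ for a subspace $W\subset\Hom(A,B)$ of dimension at most $2$. Conversely, if $\dim W=2$, then $[W]=\Sigma(C)$ for some $C$.
\end{lemma}

\begin{proof}
Suppose that $\Cone(f)\in\Sigma(C)$, so that there is a triangle $\Cone(f)\to C\to A[1]$. Apply the octahedral axiom to $B\to\Cone(f)\to C$. We obtain a triangle and a morphism
\begin{equation}\label{unip}
A\stackrel{\iota}{\lto}N\stackrel{p}{\lto}A\lto A[1],\qquad g:N\lto B,
\end{equation}
such that $g\iota=f$ and $C\cong\Cone(g)$.

We claim that for any data \eqref{unip} one has $\Sigma(\Cone(g))=[W]$, where $W=g\circ\Hom(A,N)$. This proves the lemma. Indeed, $\Hom(A,N)$ has dimension at most $2$, and every two-dimensional $W$ is obtained from $N=A\oplus A$.

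Let $\Cone(f')\in\Sigma(\Cone(g))$. The construction above gives $\iota':A\to N'$ and $g':N'\to B$ with $N'\in A*A$, $f'=g'\iota'$ and $\Cone(g')\cong\Cone(g)$. By Lemma \ref{cones} we have $f'=bga\iota'$. Hence $\Cone(f')\in[W]$.

Conversely, let $f'=g\iota'\ne0$ with $\iota':A\to N$. If $p\iota'=0$, then $\iota'=\iota a$ for an automorphism $a$. Otherwise $p\iota'$ is invertible, and $(\iota,\iota'):A\oplus A\to N$ is an isomorphism. In both cases $\Cone(\iota')\cong A$. The octahedral axiom now gives a triangle $A\to\Cone(f')\to\Cone(g)\to A[1]$. So $\Cone(f')\in\Sigma(\Cone(g))$.
\end{proof}

The next lemma is a converse to the octahedral axiom.

\begin{lemma}[Composition]\label{comp}
Assume that $A\prec B$, $B\prec Z$ and $A\prec Z$. Let $s:A\to B$, $f:B\to Z$ and $u:A\to Z$ be nonzero. Then $\Cone(u)\in\Cone(s)*\Cone(f)$ if and only if $u$ lies in the orbit of $fbs$ for some automorphism $b$ of $B$.
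\end{lemma}

\begin{proof}
The condition is sufficient by the octahedral axiom. Suppose now that there is a triangle
$$
\Cone(s)\lto\Cone(u)\stackrel{h}{\lto}\Cone(f)\lto\Cone(s)[1].
$$
We have $j_u\ne0$ because $\Hom(Z,A)=0$. Also $\Hom(Z,\Cone(s))=0$, because $\Hom(Z,B)=\Hom(Z,A[1])=0$. Therefore $hj_u\ne0$. Since $\Hom(Z,B[1])=0$, we can write $hj_u=j_fc$, and $c$ is an automorphism of the brick $Z$. Replacing $u$ by $cu$ and $j_u$ by $j_uc^{-1}$, we may assume that $c=1$. Then there is $s':A\to B$ such that $(s',1_Z,h)$ is a morphism from the triangle on $u$ to the triangle on $f$. In particular, $u=fs'$.

The morphism $h$ is the only one that completes $(s',1_Z)$ to a morphism of triangles. Indeed, the difference of two completions factors through $j_f$, and $\Hom(\Cone(u),Z)=0$ by Lemma \ref{points}. So $h$ coincides with the completion given by the octahedral axiom for $u=fs'$, whose cone is $\Cone(s')[1]$. Hence $\Cone(s')\cong\Cone(s)$, and $s'$ lies in the orbit of $s$ by Lemma \ref{points}.
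\end{proof}

\section{Proof of Theorem \ref{gen}}\label{pfgen}

We first treat a single pair $i<j$. Put $K_i=\End(P'_i)$. This is a division ring by Lemma \ref{basic}.

\begin{prop}\label{pair}
There are a ring isomorphism $\sigma_{ij}:k\to K_i$ and a $\sigma_{ij}$-semilinear bijection
$$
\theta_{ij}:\Hom(P_i,P_j)\lto\Hom(P'_i,P'_j)
$$
such that $\varphi(\Cone(s))\cong\Cone(\theta_{ij}(s))$ for all $s\ne0$. Moreover, there is a map $\tau_{ij}:K_j\to K_i$ such that $bt=t\,\tau_{ij}(b)$ for all $b\in K_j$ and $t\in\Hom(P'_i,P'_j)$.
\end{prop}

\begin{proof}
Put $V=\Hom(P_i,P_j)$ and $V'=\Hom(P'_i,P'_j)$. The latter is a $K_j$--$K_i$-bimodule. By Lemmas \ref{basic} and \ref{points} we have $\varphi(\Pi(A,B))=\Pi(\varphi A,\varphi B)$ whenever $A\prec B$. So $\varphi$ identifies the points of the projective space $\bbP(V)$ with the nonzero orbits in $V'$. It also takes $\Sigma(C)$ to $\Sigma(\varphi C)$. For $0\ne t\in V'$ let $M(t)$ be the union of the orbit of $t$ and $0$. Two sets of this form either coincide or meet only in $0$.

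\smallskip
\noindent{\bf Step 1.} {\it Each $M(t)$ is a subbimodule of $V'$.}
Let $ks\in\bbP(V)$ correspond to the orbit of $t$, and choose $Z$ for $s$ as in Definition \ref{coord} c). By Lemma \ref{comp}, a nonzero $v\in V$ satisfies $\Hom(P_j,Z)\circ v=0$ if and only if
$$
(\Cone(v)*Q)\cap\Pi(P_i,Z)=\varnothing\quad\text{for all }Q\in\Pi(P_j,Z).
$$
The same criterion holds in $\cT'$ for $P'_i$, $P'_j$ and $\varphi Z$, and $\varphi$ preserves it. Therefore
$$
M(t)=\{v\in V'\mid\Hom(P'_j,\varphi Z)\circ v=0\},
$$
which is a subbimodule.

\smallskip
\noindent{\bf Step 2.} {\it One has $M(t)=tK_i$.}
Choose $r\in V'\setminus M(t)$, and let $0\ne t'\in M(t)$. Apply Lemma \ref{lines} first in $\cT'$ and then in $\cT$. It shows that the set $[rK_i+tK_i]$ corresponds to a point or a line of $\bbP(V)$. It contains the two distinct points given by $r$ and $t$, so it corresponds to the line through them. The same holds for $[rK_i+t'K_i]$. Hence the orbit of $r+t'$ meets $rK_i+tK_i$, that is,
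$$
r+t'=b(r\alpha+t\beta)\qquad\text{with }b\in K_j^\times,\ \alpha,\beta\in K_i.
$$
Since $M(r)\cap M(t)=0$, we get $r=br\alpha$ and $t'=bt\beta$. In particular $\alpha\ne0$. The element
$$
b(r+t)\alpha-(r+t)=bt\alpha-t
$$
lies in $M(r+t)$ and in $M(t)$ by Step 1. These sets are different because $r+t\notin M(t)$, so the element is zero. Thus $t'=t\alpha^{-1}\beta\in tK_i$.

\smallskip
\noindent{\bf Step 3.}
By Step 2 the nonzero orbits are the points of the projective space of the right $K_i$-vector space $V'$. By Lemma \ref{lines}, in both projective spaces the lines are exactly the sets $\Sigma(C)$ with more than one element. So $\varphi$ gives a bijection $\bbP(V)\to\bbP(V')$ under which lines correspond to lines. Since $\dim V\ge3$, the fundamental theorem of projective geometry \cite[Th.~2.26]{Ar} says that it is induced by a bijection $\theta_{ij}$ that is semilinear with respect to an isomorphism $\sigma_{ij}:k\to K_i$.

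In particular, $K_i$ is a field. An element $b\in K_j$ acts on $V'$ by a $K_i$-linear map. By Step 2 this map preserves every one-dimensional subspace, so it is multiplication by a scalar $\tau_{ij}(b)$.
\end{proof}

Now let $i<j<l$, and let $s:P_i\to P_j$ and $f:P_j\to P_l$ be nonzero. Then $fs\ne0$. Apply $\varphi$ to the relation $\Cone(fs)\in\Cone(s)*\Cone(f)$, and use Lemma \ref{comp} in $\cT'$. By Proposition \ref{pair} all the automorphisms that appear can be moved to the right, and we obtain
\begin{equation}\label{mult}
\theta_{jl}(f)\,\theta_{ij}(s)=\theta_{il}(fs)\,c(f,s),\qquad c(f,s)\in K_i^\times.
\end{equation}

If $s$ and $s'$ are linearly independent, then so are $\theta_{il}(fs)$ and $\theta_{il}(fs')$, by Definition \ref{coord} b). Additivity then gives $c(f,s)=c(f,s+s')=c(f,s')$. If $s$ and $s'$ are proportional, we compare both with a third morphism independent of them. So $c(f,s)$ does not depend on $s$. In the same way it does not depend on $f$. Denote it by $c_{ijl}$.

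Multiplying $s$ in \eqref{mult} by a scalar, we find $\sigma_{ij}=\sigma_{il}$. Thus $\sigma_i=\sigma_{ij}$ depends only on $i$. Multiplying $f$ by a scalar, we find $\tau_{ij}\sigma_j=\sigma_i$. Identify each $K_i$ with $k$ by means of $\sigma_i$. Then $\cP'$ becomes a $k$-linear category, the maps $\theta_{ij}$ become $k$-linear, and $c_{ijl}\in k^\times$.

By induction on $l-i\ge2$ we rescale $\theta_{il}$ so that $c_{i,i+1,l}=1$. This does not change cones. Associativity, applied to three nonzero morphisms, gives
$$
c_{ijm}\,c_{jlm}=c_{ijl}\,c_{ilm}\qquad\text{for }i<j<l<m.
$$
For $j=i+1$ this reads $c_{ilm}=c_{i+1,l,m}$. Hence $c_{ilm}=c_{l-1,l,m}=1$.

There are no nonzero morphisms $P_j\to P_i$ or $P'_j\to P'_i$ for $i<j$. So the maps $\sigma_i$ and $\theta_{ij}$ form the required isomorphism $\theta$. Finally, the maps $\tau_{ij}$ are the identity on $k'$, because $\cT'$ is $k'$-linear. Therefore the embeddings $k'\to K_i\cong k$ do not depend on $i$. They have finite degree, and they make $\theta$ linear over $k'$. This proves Theorem \ref{gen}. \qed

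\section{Construction of a quasi-functor}\label{cons}

In this section and the next we work in the setting of Theorem \ref{main} and put $\cT'=H^0(\cC)$. We denote the cohomology sheaves of a complex $E$ by $\cH^q(E)$.

Since $X$ is normal of dimension at least $2$, its local rings at closed points have depth at least $2$. By Serre vanishing and the Enriques--Severi--Zariski lemma \cite{St} we can choose a very ample line bundle $\cO(1)$ such that
\begin{equation}\label{van}
H^q(X,\cO(m))=0\quad\text{and}\quad H^1(X,\cO(-m))=0\qquad\text{for all }q>0,\ m>0.
\end{equation}

\begin{lemma}\label{ample}
The line bundles $P_i=\cO(i)$ form a coordinate sequence in $\cT$.
\end{lemma}

\begin{proof}
Condition a) follows from \eqref{van} and from $\dim X\ge2$. Condition b) holds because $X$ is integral.

For c) put $e=j-i$, let $D$ be the divisor of $s\in H^0(X,\cO(e))$, and let
$$
Z=\cO_D(j+1+e)=\Cone\bigl(s:\cO(j+1)\to\cO(j+1+e)\bigr).
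$$
By \eqref{van} we have $\End(Z)=H^0(D,\cO_D)=k$, and $\Hom(Z,\cO(l))=\Hom(Z,\cO(l)[1])=0$ for $l\le j$. So $\cO(i)\prec Z$ and $\cO(j)\prec Z$. The line bundle $\cO_D(e+1)$ on $D$ is globally generated. Hence $t$ annihilates $\Hom(\cO(j),Z)$ if and only if $t|_D=0$, that is, $t\in ks$.
\end{proof}

Apply Theorem \ref{gen}. We get an embedding $k'\hookrightarrow k$, by which we regard $X$ as a projective scheme over $k'$, and a $k'$-linear isomorphism $\theta:\cP\to\cP'$.

Let $\cB\subset\cC$ be the full DG subcategory with objects $P'_i$. By Lemma \ref{basic} its complexes of morphisms have no cohomology in negative degrees. As in \cite[\S4]{LO}, we truncate these complexes and obtain DG functors
$$
\cP\stackrel{\theta}{\cong}H^0(\cB)\longleftarrow\tau_{\le0}\cB\lto\cC,
$$
where the arrow to $H^0(\cB)$ is a quasi-equivalence. So restriction of representable DG modules defines a quasi-functor from $\cC$ to the derived DG category of right $\cP$-modules.

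A right $\cP$-module is the same as a graded module over $S=\bigoplus_{m\ge0}H^0(X,\cO(m))$, and passage to the associated sheaf is exact. Composing, we obtain a quasi-functor
$$
\rho:\cC\lto\cD_{dg}(\Qcoh X).
$$
Put $R=H^0(\rho)$. By construction, functorially in $C\in\cT'$,
\begin{equation}\label{cohom}
\cH^q(R(C))\ \text{ is the sheaf associated with }\ \bigoplus_m\Hom(P'_{-m},C[q]).
\end{equation}

For $E\in\cT$ put $\psi(E)=R(\varphi(E))$. The map $\psi$ commutes with shifts, and $\psi(A*C)\subset\psi(A)*\psi(C)$, where the right-hand side is formed in $D(\Qcoh X)$. We will use repeatedly that for $E\in D^b(\coh X)$ Serre's theorems give
\begin{equation}\label{serre}
\Hom(\cO(i),E[q])=H^0(X,\cH^q(E)(-i))\qquad\text{for }i\ll0,
\end{equation}
and that this group vanishes for $i\ll0$ only if $\cH^q(E)=0$.

\begin{lemma}\label{psi}
\begin{enumerate}
\item[a)] If $\cH^q(E)=0$, then $\cH^q(\psi E)=0$.
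\item[b)] The functor $R\circ\theta$ is isomorphic to the inclusion of $\cP$.
\item[c)] If $D$ is the divisor of a nonzero section of $\cO(e)$, $e>0$, then $\psi(\cO_D(j))\cong\cO_D(j)$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) follows from \eqref{serre}, Lemma \ref{basic} b) and \eqref{cohom}. In particular, $R(P'_j)$ is a sheaf. By \eqref{cohom} the isomorphism $\theta$ identifies it, naturally in $P_j\in\cP$, with the sheaf associated with $S(j)$. This proves b). Part c) follows from b), since $\varphi(\Cone(s))\cong\Cone(\theta(s))$ and $R$ is exact.
\end{proof}

\begin{prop}\label{ff}
The functor $R:\cT'\to D(\Qcoh X)$ is fully faithful.
\end{prop}

\begin{proof}
Let $\cT_0\subset\cT$ be the smallest strictly full triangulated subcategory containing all $\cO(i)$, and put $\cT'_0=\varphi(\cT_0)$. The Koszul complex on a basis of $H^0(X,\cO(1))$ is exact. Therefore, for each $j$, the category $\cT_0$ is already generated by the $\cO(i)$ with $i<j$. By Lemma \ref{basic} d), the category $\cT'_0$ is generated by the $P'_i$ with $i<j$.

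For $i<j$ the functor $R$ is bijective on $\Hom(P'_i,P'_j[q])$. For $q=0$ this is Lemma \ref{psi} b). For $q\ne0$ both sides vanish, by \eqref{van} and Lemma \ref{basic} b). It follows that $R$ is bijective on $\Hom(C,P'_j[q])$ for all $C\in\cT'_0$ and all $j,q$. Hence $R$ is fully faithful on $\cT'_0$. Note also that $R(\cT'_0)$ consists of perfect complexes.

Every $E\in\cT$ has a bounded above resolution by finite sums of line bundles $\cO(i)$. Its stupid truncations give, for every $N$, a relation
\begin{equation}\label{approx}
E\in Q*K,\qquad Q\in\cT_0,\quad K\in\cT,\quad \cH^q(K)=0\ \text{ for }q>-N.
\end{equation}
So there is a triangle $\varphi Q\to\varphi E\to\varphi K$ in $\cT'$. By Lemma \ref{psi} a), the complex $\psi K$ also has no cohomology in degrees $q>-N$.

Let $Q_1\in\cT_0$. The complexes $Q_1$ and $\psi Q_1$ are perfect. So for large $N$ and $q=-1,0$ we have
$$
\Hom(Q_1,K[q])=0\qquad\text{and}\qquad\Hom(\psi Q_1,\psi K[q])=0.
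$$
The first equality gives $\Hom(\varphi Q_1,\varphi K[q])=0$. Since $R$ is bijective on $\Hom(\varphi Q_1,\var\varphi Q)$, it is bijective on $\Hom(\varphi Q_1,\varphi E)$. This holds for all $Q_1\in\cT_0$ and $E\in\cT$.

Finally, let $F\in\cT$ be arbitrary. The complexes $F$ and $\psi F$ are cohomologically bounded. So for large $N$ in \eqref{approx} and $q=0,1$ the groups
$$
\Hom(K,F[q]),\qquad\Hom(\varphi K,\varphi F[q]),\qquad\Hom(\psi K,\psi F[q])
$$
vanish. Since $R$ is bijective on $\Hom(\varphi Q,\varphi F)$, it is bijective on $\Hom(\varphi E,\varphi F)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

Say that $E\in\cT$ is {\it fixed} if $\psi(E)\cong E$. We will show that every object is fixed. The proof reduces an arbitrary complex to an ideal sheaf by taking cones of morphisms from very negative line bundles, one at a time.

\begin{lemma}\label{descent}
Let $E\in\cT$ satisfy $\cH^q(E)=0$ for $q>0$. There is an $i_0$ with the following property. If $i<i_0$ and the cone of some morphism $v:\cO(i)\to E$ is fixed, then $E$ is fixed.
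\end{lemma}

\begin{proof}
Resolve $E$ by a complex $\cdots\to L^{-1}\to L^0$ of finite sums of line bundles $\cO(m)$. Choose $i_0$ smaller than all the twists that occur in $L^0$ and $L^{-1}$. For $i<i_0$ it follows from \eqref{van} that
$$
\Hom(E,\cO(i))=\Hom(E,\cO(i)[1])=0.
$$
Put $C=\Cone(v)$. Then $\Hom(C,\cO(i)[1])$ is one-dimensional over $k$ and is spanned by the connecting morphism. Hence
$$
\cO(i)*C=\{E,\ \cO(i)\oplus C\}.
$$
Since $\cO(i)$ and $C$ are fixed, $\psi E$ belongs to this set. By Lemma \ref{basic} b) and Proposition \ref{ff} we have $\Hom(\psi E,\cO(i))=0$. So $\psi E\cong E$.
\end{proof}

\begin{lemma}\label{ideals}
Let $I\subset\cO_X$ be an ideal sheaf that belongs to $\cT$. Then $I(j)$ is fixed for every $j$.
\end{lemma}

\begin{proof}
Let $Z$ be the subscheme defined by $I$. Applying $\psi$ to $\cO(j)\in I(j)*\cO_Z(j)$, we get a triangle
$$
\psi(I(j))\lto\cO(j)\lto\psi(\cO_Z(j)).
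$$
Its vertices are sheaves by Lemma \ref{psi} a), so it is a short exact sequence. Thus $\psi(I(j))\cong I'(j)$ and $\psi(\cO_Z(j))\cong\cO_{Z'}(j)$ for a closed subscheme $Z'$ with ideal sheaf $I'$. It suffices to show that $Z$ and $Z'$ are contained in the same divisors $D$ of sections of $\cO(e)$, $e>0$.

The inclusion $Z\subset D$ holds if and only if there is a surjection $\cO_D(j)\to\cO_Z(j)$, that is, if and only if
\begin{equation}\label{incl}
\cO_D(j)\in K*\cO_Z(j)
\end{equation}
for some sheaf $K\in\cT$. In this case Lemma \ref{psi} gives a surjection $\cO_D(j)\to\cO_{Z'}(j)$, so $Z'\subset D$.

Conversely, let $Z'\subset D$. By Proposition \ref{ff} the surjection $\cO_D(j)\to\cO_{Z'}(j)$ comes from a morphism $\varphi(\cO_D(j))\to\varphi(\cO_Z(j))$. Complete this morphism to a triangle and apply $\varphi^{-1}$. We obtain \eqref{incl} for an object $K\in\cT$ such that $\psi K$ is a coherent sheaf. For $q\ne0$ and $i\ll0$ we then have $\Hom(\cO(i),\psi K[q])=0$, and hence $\Hom(\cO(i),K[q])=0$. By \eqref{serre} the object $K$ is a sheaf, so $Z\subset D$.
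\end{proof}

The following lemma is a version of the classical theorem on Bourbaki sequences. We include a proof that also works over finite fields.

\begin{lemma}\label{bourbaki}
Let $E$ be a torsion-free coherent sheaf of rank at least $2$ on $X$. For arbitrarily negative $i$ there is an injection $v:\cO(i)\to E$ with torsion-free cokernel.
\end{lemma}

\begin{proof}
The open set $U$ on which $E$ is locally free contains all points of codimension one. Say that a section vanishes along a prime divisor if it is zero in the fibre at the generic point of the divisor. It is enough to find sections $v\in H^0(E(-i))$, with $-i$ arbitrarily large, that vanish along no prime divisor. Indeed, the saturation of $\cO(i)$ in $E$ is then a torsion-free sheaf of rank one that equals $\cO(i)$ in codimension one. So it equals $\cO(i)$, because $X$ is normal.

We use that sections of a sufficiently high twist of a coherent sheaf take arbitrary values at a given finite set of closed points. Take a nonzero $w\in H^0(E(m))$. Then choose $w'\in H^0(E(m'))$ that is generically independent of $w$ and does not vanish along any of the finitely many prime divisors along which $w$ vanishes.

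Let $D_1,\dots,D_p$ be the prime divisors along which $w\wedge w'$ vanishes. Pick distinct closed points $x_a\in D_a\cap U$ at which $w$ and $w'$ are not both zero. Choose a nonzero $s\in H^0(\cO(d))$, $d>0$, such that $s(x_a)\ne0$ exactly when $w(x_a)\ne0$. Then choose $t\in H^0(\cO(d'))$, with $d'>0$ prime to $d$, such that $t(x_a)\ne0$ exactly when $w(x_a)=0$, and such that $t$ vanishes along no component of the divisor of $s$.

There are arbitrarily large $\alpha$ and $\beta$ with $\alpha d+m=\beta d'+m'$. The section
$$
v=s^\alpha w+t^\beta w'
$$
is nonzero at each $x_a$, so it does not vanish along $D_a$. Along any other prime divisor $w$ and $w'$ are independent, and $s$ and $t$ do not both vanish.
\end{proof}

\begin{prop}\label{fixed}
Every object of $\cT$ is fixed.
\end{prop}

\begin{proof}
A torsion-free sheaf of rank one embeds in some $\cO(j)$. So if it lies in $\cT$, it is fixed by Lemma \ref{ideals}. By Lemmas \ref{descent} and \ref{bourbaki} and induction on the rank, all torsion-free sheaves in $\cT$ are fixed.

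Now let $E\in\cT$ be arbitrary. After a shift, its cohomology lies in degrees $[-a,0]$ with $a\ge0$. We use induction on $a$. If $\cH^0(E)\ne0$, then by \eqref{serre} there is $v:\cO(i)\to E$, with $i$ as in Lemma \ref{descent}, that is nonzero on $\cH^0$. It is enough to show that $\Cone(v)$ is fixed. This object again has no cohomology in positive degrees, and $\cH^0(\Cone(v))$ is a proper quotient of $\cH^0(E)$.

Since $\cH^0(E)$ is noetherian, after finitely many such steps we reach an object $E_1\in\cT$ with $\cH^0(E_1)=0$. It is enough to show that $E_1$ is fixed. By the octahedral axiom there is a triangle
$$
N\lto E\lto E_1\lto N[1],
$$
where $N$ is an iterated extension of line bundles. If $a=0$, then $E_1[-1]$ is a subsheaf of $N$, so it is torsion-free and fixed. If $a>0$, then the cohomology of $E_1$ lies in degrees $[-a,-1]$, and $E_1$ is fixed by induction.
\end{proof}

By Propositions \ref{ff} and \ref{fixed}, the functor $R$ is fully faithful with essential image $\cT$, and it induces $\varphi^{-1}$ on objects. Therefore $\rho$ is a quasi-equivalence from $\cC$ to $\cT_{dg}$. Its inverse $\Phi$ satisfies part (1) of Theorem \ref{main}.

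For part (2) we use the following result on ample sequences, due to Orlov and Lunts--Orlov \cite[Prop.~9.2, 9.3, 9.6 and Rem.~9.7]{LO}. Let $X$ be a projective scheme over a field such that $\cO_X$ has no nonzero subsheaf of dimension $0$. If a linear exact autoequivalence of $\Perf(X)$ or $D^b(\coh X)$ is isomorphic to the identity on the full subcategory $\{\cO(i)\}_{i\in\bbZ}$, then it is isomorphic to the identity.

Let $F$ be as in (2). The exact autoequivalence $G=R\circ F$ of $\cT$ preserves the isomorphism class of every object. Choose isomorphisms $G(\cO(i))\cong\cO(i)$. For $i<j$ and nonzero $s:\cO(i)\to\cO(j)$, the morphisms $s$ and $G(s)$ have isomorphic cones. By Lemma \ref{points} they are proportional. Since $G$ is additive, the argument following \eqref{mult} shows that $G(s)=c_{ij}s$ with $c_{ij}\in k^\times$ independent of $s$.

Replacing $s$ by a multiple, we see that $G$ is the identity on $\End(\cO(i))=k$. So the two embeddings of $k'$ coincide, and $G$ is $k'$-linear. Since $c_{ij}c_{jl}=c_{il}$, we can rescale the chosen isomorphisms so that all $c_{ij}$ equal $1$. By the result just quoted, $G$ is isomorphic to the identity. Hence $F\cong H^0(\Phi)$, and Theorem \ref{main} is proved. \qed

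\section{Applications to kernels, reconstruction, and Hall algebras}\label{appl}

For schemes $X$ and $Y$ over $k'$ and a complex $\cE$ on $X\times_{k'}Y$ put
$$
\Phi_{\cE}(-)=\mathbf Rp_{2*}\bigl(\cE\otimes^{\mathbf L}p_1^*(-)\bigr).
$$

\begin{cor}\label{kernel}
Let $X$ be a normal projective variety of dimension at least $2$, and let $Y$ be a projective scheme over a field $k'$. Let $\varphi$ be a collineation from $\Perf(X)$ to $\Perf(Y)$, or from $D^b(\coh X)$ to $D^b(\coh Y)$. Then $X$ has a structure of a projective $k'$-scheme, and there is an object $\cE\in D^b(\coh(X\times_{k'}Y))$ such that $\Phi_{\cE}$ is an equivalence and $\varphi(E)\cong\Phi_{\cE}(E)$ for all $E$. If $H^0(Y,\cO_Y)=k'$, then $k'\to H^0(X,\cO_X)$ is an isomorphism.
\end{cor}

\begin{proof}
By Theorem \ref{main}, $\varphi$ is induced by a $k'$-linear exact equivalence. Since $X$ is projective and $\cO_X$ has no zero-dimensional torsion, every such equivalence has the form $\Phi_{\cE}$ with $\cE$ bounded and coherent \cite[Cor.~9.13 and 9.17]{LO}. The last claim is Remark \ref{degree}.
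\end{proof}

Taking $Y=X$, we obtain a description of all symmetries of the relation $B\in A*C$.

\begin{cor}
Let $X$, $k$ and $\cT$ be as in Theorem \ref{main}. The group of collineations of $\cT$ is isomorphic to the group of isomorphism classes of exact autoequivalences of $\cT$ that are semilinear with respect to an automorphism of $k$. In particular, every collineation of $\cT$ preserves direct sums.
\end{cor}

\begin{proof}
The natural map from the second group to the first is surjective by Theorem \ref{main} (1) and Remark \ref{degree}. It is injective by Theorem \ref{main} (2).
\end{proof}

\begin{cor}\label{BO}
Let $X$ and $Y$ be smooth projective varieties over algebraically closed fields $k$ and $k'$. Assume that $\dim X\ge2$ and that $\omega_X$ or $\omega_X^{-1}$ is ample. If there is a collineation from $D^b(\coh X)$ to $D^b(\coh Y)$, then $k\cong k'$, and $X$ and $Y$ are isomorphic as schemes.
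\end{cor}

\begin{proof}
Corollary \ref{kernel} identifies the two fields and gives a linear exact equivalence. By the theorem of Bondal and Orlov \cite{BO}, a smooth projective variety derived equivalent to $X$ is isomorphic to $X$.
\end{proof}

Finally, let $X$ be a projective scheme over a finite field. The derived Hall algebra $\operatorname{DH}(X)$ of $\Perf(X)$, defined by To\"en \cite{To}, is an associative $\bbQ$-algebra with a basis $\{e_A\}$ indexed by isomorphism classes of objects. The coefficient of $e_B$ in $e_Ae_C$ is a positive multiple of the number of morphisms $A\to B$ with cone isomorphic to $C$. So it is nonzero exactly when $B\in A*C$.

\begin{cor}\label{hall}
Let $X$ and $Y$ be projective schemes over finite fields, and assume that $X$ is a normal variety of dimension at least $2$. Consider a bijection between the bases of $\operatorname{DH}(X)$ and $\operatorname{DH}(Y)$ under which the nonzero structure constants correspond to the nonzero ones. Then it is induced by a Fourier--Mukai equivalence $\Perf(X)\to\Perf(Y)$. This applies, in particular, to every algebra isomorphism that takes basis vectors to multiples of basis vectors.
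\end{cor}

\begin{proof}
Such a bijection is a collineation, so Corollary \ref{kernel} applies.
\end{proof}

\end{document}
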